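\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Sph}{\mathbf{S}^3}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Lattice points on the three-sphere]{Lattice points in curved domains on the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the representations of $n$ by a positive definite quaternary quadratic form whose directions lie in a fixed smooth domain. If the umbilics of the boundary are non-degenerate, we obtain the error term $O(n^{2/3+\epsilon})$ in place of the classical $O(n^{3/4+\epsilon})$.
\end{abstract}

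\maketitle

\tableofcontents

\section{Introduction}

Every positive definite integral quadratic form in four variables can be written as $Q(v)=|v|^2/2$ on an even lattice $\Lambda\subset\R^4$. Put $\hat v=v/|v|$, and for a subset $\Omega$ of the unit sphere $\Sph$ let
$$
N(n,\Omega)=\#\{v\in\Lambda:\ Q(v)=n,\ \hat v\in\Omega\},\qquad N(n)=N(n,\Sph).
$$
Our main result is the following asymptotic formula.

\begin{thm}\label{mainthm}
Let $\Omega\subset\Sph$ be a domain bounded by a smooth closed surface $\Sigma$ with principal curvatures $\kappa_1,\kappa_2$. Assume that the set $\mathcal U$ of umbilics of $\Sigma$ is finite and that
\begin{equation}\label{umbilic}
|\kappa_1(\sigma)-\kappa_2(\sigma)|\gg\min(1,\dist(\sigma,\mathcal U)),\qquad\sigma\in\Sigma.
\end{equation}
Then for all $n\ge1$ and $\epsilon>0$
\begin{equation}\label{main formula}
N(n,\Omega)=\mu(\Omega)N(n)+O_{\Lambda,\Omega,\epsilon}(n^{2/3+\epsilon}),
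\end{equation}
where $\mu$ is the invariant probability measure on $\Sph$.
\end{thm}

\begin{rem*}
Condition \eqref{umbilic} says that the traceless part of the second fundamental form vanishes transversally. It holds for an open and dense set of surfaces, and it involves no Diophantine assumption. Examples are thin tubes around closed curves and stereographic images of triaxial ellipsoids. By the Poincar\'e--Hopf theorem, umbilics are present unless all components of $\Sigma$ are tori.
\end{rem*}

\begin{rem*}
The theorem does not cover spherical caps, whose boundary consists of umbilics. Nor does it reach the exponent $1/2$ suggested by square-root cancellation.
\end{rem*}

Let us compare \eqref{main formula} with earlier work. The asymptotic behaviour of $N(n)$ goes back to Kloosterman \cite{Kl}, and the equidistribution of the directions $\hat v$ was studied by Pommerenke \cite{Po} and Malyshev \cite{Mal}. With Weil's bound for Kloosterman sums, the circle method gives the error term $O(n^{3/4+\epsilon})$ when $\Omega$ is replaced by a smooth weight, see Heath-Brown \cite{HB}. Magyar \cite{Mag} applied this method to caps with Diophantine centres.

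Another approach, used by Golubeva and Fomenko \cite{GF}, starts from the expansion $\sum_{k\ge0}f_k$ of the characteristic function of $\Omega$ in spherical harmonics. Smoothing at scale $1/T$ costs $O(n^{1+\epsilon}/T)$ and essentially leaves the sum
\begin{equation}\label{Weyl sums}
\sum_{1\le k\le T}\Bigl|\sum_{Q(v)=n}f_k(\hat v)\Bigr|.
\end{equation}
The inner sums are Fourier coefficients of cusp forms of weight $k+2$. For sums of four squares, Deligne's theorem in the form used by Lubotzky, Phillips and Sarnak \cite{LPS} bounds them by $n^{1/2+\epsilon}k\|f_k\|_2$. Thus \eqref{Weyl sums} is $O(n^{1/2+\epsilon}T)$, and the choice $T=n^{1/4}$ leads again to
\begin{equation}\label{classical}
N(n,\Omega)=\mu(\Omega)N(n)+O(n^{3/4+\epsilon}).
\end{equation}
We know of no smaller exponent in the literature for a general smooth domain. Special domains behave better. A tube around a great circle is the preimage of a cap under a Hopf map, and in that case the argument of \cite{LPS} on the two-sphere gives the exponent $2/3$ for sums of four squares.

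We improve \eqref{classical} by showing that the cusp forms in question have small Petersson norms. Let $\Lambda^{\sharp}$ be the dual lattice. For a spherical harmonic $P$ of degree $k\ge1$ define
\begin{equation}\label{nu def}
\nu(P)=\sum_{\beta\in\Lambda^\sharp/\Lambda}\ \sum_{m>0}\frac{e^{-m/k}}{m}\Bigl|\sum_{\substack{v\in\beta+\Lambda\\Q(v)=m}}P(\hat v)\Bigr|^2 ,
\end{equation}
where $m$ runs over the positive values of $Q$ on $\beta+\Lambda$. This quantity majorises the normalised Petersson norm of the theta series of $P$.

\begin{thm}\label{normthm}
Let $\Omega$ be as in Theorem \ref{mainthm}. Then for $T\ge1$
\begin{equation}\label{norm bound}
\sum_{1\le k\le T}\nu(f_k)\ll_{\Lambda,\Omega,\epsilon}T^{\epsilon}.
\end{equation}
\end{thm}

This is what square-root cancellation in the sums over $v$ would give, and it bounds \eqref{Weyl sums} by $(nT)^{1/2+\epsilon}$.

Estimating the norm of a theta series by integrating over a Siegel domain is a known device, see Blomer \cite{Bl} and Duke \cite{Du}. As in the work of Khayutin, Nelson and Steiner \cite{KNS}, it leads to counting pairs of lattice vectors of equal length. In our case the two vectors must also lie on almost the same parallel surface of $\Sigma$. We bound the number of such pairs by a self-improving argument that alternates between positivity and duality. This principle is taken from Huang's work \cite{Hu} on rational points near hypersurfaces; here the duality is supplied by a non-negative modular function. The argument needs distinct principal curvatures. To treat umbilics we carry it out uniformly under an anisotropic rescaling about the focal direction.

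\section{Notation and preliminary results}\label{section:notation}

We write $e(x)=\exp(2\pi ix)$ and $z=x+iy$. The dot product is extended bilinearly to complex vectors. Implied constants may depend on $\Lambda$ and $\epsilon$. The letters $c$ and $C$, when they are not matrix entries, denote small and large positive constants. Let $\mathcal F$ be the standard fundamental domain of $SL_2(\Z)$ and let $\mathcal F(H)=\{z\in\mathcal F:y\le H\}$.

For $w\in\C^4$ let $\Theta(z,w)$ be the vector with components
$$
\Theta_\beta(z,w)=\sum_{v\in\beta+\Lambda}e(Q(v)z+v\cdot w),\qquad\beta\in\Lambda^\sharp/\Lambda.
$$
By Poisson summation (see \cite[Chapter 10]{Iw1}), for each $\gamma\in SL_2(\Z)$ with bottom row $(c,d)$ there is a unitary matrix $\varrho(\gamma)$ such that
\begin{equation}\label{Jacobi}
\Theta\Bigl(\gamma z,\frac{w}{cz+d}\Bigr)=(cz+d)^2e\Bigl(\frac{c\,w\cdot w}{2(cz+d)}\Bigr)\varrho(\gamma)\Theta(z,w).
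\end{equation}

\begin{lem}\label{lem:Deligne}
For every spherical harmonic $P$ of degree $k\ge1$
$$
\Bigl|\sum_{v\in\Lambda,\ Q(v)=n}P(\hat v)\Bigr|^2\ll n^{1+\epsilon}\nu(P),
$$
uniformly in $k$.
\end{lem}
\begin{proof}
Regard $P$ as a homogeneous polynomial and put
$$\theta_\beta(z)=\sum_{v\in\beta+\Lambda}P(v)e(Q(v)z).$$
Then $\theta_0\in S_{k+2}(\Gamma_0(\ell),\chi)$, where $\ell$ and $\chi$ depend only on $\Lambda$, see \cite[Chapter 10]{Iw1}. The coefficients of any form $f$ in this space satisfy
\begin{equation}\label{coefficient}
|a_f(n)|^2\ll n^{\epsilon}\frac{(4\pi n)^{k+1}}{\Gamma(k+1)}\|f\|^2.
\end{equation}
Indeed, by \cite{SPY} the space has an orthonormal basis of forms
$$\|g\|^{-1}\sum_{d\mid\ell}c_dd^{k/2+1}g(dz),\qquad c_d\ll_\ell1,$$
with $g$ a normalised newform of level dividing $\ell$. So \eqref{coefficient} follows from Cauchy's inequality, Deligne's bound \cite{De} $a_g(n)\ll n^{(k+1)/2+\epsilon}$, and the estimate $\sum_g\|g\|^{-2}\ll_\ell(4\pi)^{k+1}/\Gamma(k+1)$ given by Petersson's formula.

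Applying $P(\partial/\partial w)$ to \eqref{Jacobi} at $w=0$ shows that $y^{k+2}\sum_\beta|\theta_\beta(z)|^2$ is invariant under $SL_2(\Z)$. Hence
\begin{multline*}
\|\theta_0\|^2\ll\int_{\sqrt3/2}^\infty\int_0^1y^k\sum_\beta|\theta_\beta(z)|^2dxdy\\
=\frac{2^k}{(4\pi)^{k+1}}\sum_{\beta}\sum_m\frac{\Gamma(k+1,2\sqrt3\pi m)}{m}\Bigl|\sum_{\substack{v\in\beta+\Lambda\\Q(v)=m}}P(\hat v)\Bigr|^2.
\end{multline*}
It remains to use $\Gamma(k+1,u)\le2\Gamma(k+1)e^{-u/(2k+2)}$ and \eqref{coefficient}.
\end{proof}

Next we describe the families of planes that will arise as normal planes of $\Sigma$. Fix $C_0\ge1$ and let $B=[0,1]^2$. For $0<r\le1$, an \emph{$r$-family} is a pair of $C^1$ maps $e_1,e_2:B\to\Sph$ with $e_1\cdot e_2=0$ and the following properties. The rescaled differentials
$$X_1=r^{-2}de_1,\qquad X_2=r^{-1}de_2$$
take values orthogonal to both $e_1$ and $e_2$, are bounded by $C_0$, are $C_0$-Lipschitz, and satisfy
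\begin{equation}\label{nondegenerate}
|X_2w|\ge C_0^{-1}|w|,\qquad\|A_1X_1+A_2X_2\|\ge C_0^{-1}|A|\qquad(w,A\in\R^2).
\end{equation}
Until the end of Section \ref{section:pairs}, constants may depend on $C_0$, but not on $r$ or on the family.

Let $\rr=\operatorname{diag}(r^2,r)$. For $v\in\R^4$ and $\xi\in B$ put
$$\Delta_\xi v=(v\cdot e_1(\xi),\,v\cdot e_2(\xi)),$$
and let $\Pi_\xi v$ be the component of $v$ orthogonal to $e_1(\xi)$ and $e_2(\xi)$. Writing $A=\rr\Delta_\xi v$ and differentiating in $\xi$, we get
\begin{equation}\label{derivatives}
\rr^{-1}d(\Delta_\xi v)=O(|\Pi_\xi v|),\qquad d(\Pi_\xi v)=-A_1X_1-A_2X_2+O(|\Pi_\xi v|).
\end{equation}
By Gronwall's inequality it follows that
$$
\|v\|:=|\rr\Delta_0v|+|\Pi_0v|\asymp|\rr\Delta_\xi v|+|\Pi_\xi v|\qquad(\xi\in B).
$$
We also need the double sector
$$\mathcal C=\{A\in\R^2:\ 2C_0^2|A_1|\le|A_2|\}.$$

\begin{lem}\label{lem:sublevel}
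Let $v\ne0$. Let $K\subset B$ be a square of side $\delta\le c$ containing a point $\xi_0$ with $|\Pi_{\xi_0}v|\le\delta\|v\|$. Then
\begin{equation}\label{on square}
|\Pi_\xi v|\ll\delta\|v\|,\qquad|\rr^{-1}(\Delta_\xi v-\Delta_{\xi_0}v)|\ll\delta^2\|v\|\qquad(\xi\in K).
\end{equation}
For any $\rho>0$ the set $\{\xi\in K:|\Pi_\xi v|\le\rho\}$ has measure $O(\delta\rho/\|v\|)$. If $\dist(\rr\Delta_{\xi_0}v,\mathcal C)\le\delta\|v\|$, then its measure is $O(\rho^2/\|v\|^2)$.
\end{lem}
\begin{proof}
The estimates \eqref{on square} follow in turn from \eqref{derivatives}. Let $A=\rr\Delta_{\xi_0}v$ and $Y=A_1X_1(\xi_0)+A_2X_2(\xi_0)$. Since $\delta$ is small, $|A|\gg\|v\|$. On $K$ we have
$$d(\Pi_\xi v)=-Y+O(\delta\|v\|).$$
By \eqref{nondegenerate} there is a unit vector $w$ with $|Yw|\gg\|v\|$. On each segment in $K$ parallel to $w$, the component of $\Pi_\xi v$ along $Yw$ is monotone with derivative of size $\gg\|v\|$. This gives the first bound for the measure.

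Under the additional assumption, $|Yw|\ge|A_2|/C_0-C_0|A_1|\gg\|v\|$ for all unit vectors $w$. Then $|\Pi_\xi v-\Pi_{\xi'}v|\gg\|v\||\xi-\xi'|$ on $K$, which gives the second bound.
\end{proof}

Let $\mathcal P$ be the set of pairs $v,v'\in\Lambda^\sharp$ with $v-v'\in\Lambda$ and $|v|=|v'|$. Define
\begin{multline}\label{Z def}
Z(S,\rho,\eta)=r^3\int_B\int_B\#\bigl\{(v,v')\in\mathcal P:\ \|v\|,\|v'\|\le S,\\
|\Pi_\xi v|,|\Pi_{\xi'}v'|\le\rho,\ \ |\rr^{-1}(\Delta_\xi v-\Delta_{\xi'}v')|\le\eta\bigr\}\,d\xi d\xi'.
\end{multline}
We write $Z^\flat$ if in addition $\rr\Delta_\xi v$ and $\rr\Delta_{\xi'}v'$ are required to lie within $\rho$ of $\mathcal C$. A subscript $*$ means that we also require $\|v\|,\|v'\|\ge c_*S$. Here $c_*>0$ is any fixed constant, on which other constants may depend.

For fixed $\xi,\xi'$ the vector $v$ lies in a box with sides $\ll S/r^2,S/r,S,S$, and then $v'$ lies in a ball of radius $\rho+\eta$. Therefore
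\begin{equation}\label{Z trivial}
Z(S,\rho,\eta)\ll(1+S)^4(1+\rho+\eta)^4.
\end{equation}
We abbreviate $Z(S,\rho)=Z(S,\rho,\rho^2/S)$.

\begin{lem}\label{lem:comparison}
There are constants $c,C$ with $cC\le1\le C$ such that for $\rho\le\rho_1\le cS$ and $\eta\le\rho_1^2/S$
$$
Z_*(S,\rho,\eta)\ll\Bigl(\frac{\rho}{\rho_1}\Bigr)^2Z(S,C\rho_1),\qquad
Z^\flat_*(S,\rho,\eta)\ll\Bigl(\frac{\rho}{\rho_1}\Bigr)^4Z(S,C\rho_1).
$$
\end{lem}
\begin{proof}
Divide $B$ into squares of side $\delta$, where $\rho_1\le c_*S\delta\le2\rho_1$. Fix $(v,v')$ and two squares $K,K'$ such that some point of $K\times K'$ is counted on the left-hand side. By \eqref{on square}, every point of $K\times K'$ is counted by $Z(S,C\rho_1)$. By Lemma \ref{lem:sublevel}, the proportion of $K\times K'$ counted on the left-hand side is $O((\rho/\rho_1)^2)$ for $Z_*$ and $O((\rho/\rho_1)^4)$ for $Z_*^\flat$.
\end{proof}

\section{Pairs of vectors of equal length}\label{section:pairs}

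In this section we estimate $Z(S,\rho)$ by comparing it with the constant term of a modular function. For $\zeta\in\C^2$ let
$$
\vartheta(z,\zeta)=y\exp\Bigl(\frac\pi2(\zeta\cdot\zeta-|\zeta|^2)\Bigr)\int_B\Theta\bigl(z,\sqrt y(\zeta_1e_1(\xi)+\zeta_2e_2(\xi))\bigr)d\xi.
$$
The second argument $w$ of $\Theta$ satisfies $w\cdot w=y\,\zeta\cdot\zeta$ for every $\xi$. So \eqref{Jacobi} and the identity $c\bar z+d+2icy=cz+d$ give
\begin{equation}\label{theta invariance}
|\vartheta(\gamma z,\zeta')|=|\vartheta(z,\zeta)|,\qquad\zeta'=\frac{c\bar z+d}{|cz+d|}\zeta.
\end{equation}
We always write $\zeta=q-ip$ with $p,q\in\R^2$. Up to a factor of modulus one, the component $\vartheta_\beta(z,\zeta)$ equals
$$
y\int_B\sum_{v\in\beta+\Lambda}e\bigl(xQ(v)+\sqrt y\,q\cdot\Delta_\xi v\bigr)e^{-\pi|\sqrt y\Delta_\xi v-p|^2-\pi y|\Pi_\xi v|^2}d\xi.
$$

For $V\ge1$ and $\mathcal D\subset\C^2$ define
$$
I(z,\mathcal D)=\frac{r^6}{V}\int_{\mathcal D}|\vartheta(z,\zeta)|^2e^{-\pi|\rr\zeta|^2/V}dpdq,\qquad
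J(y,\mathcal D)=\int_0^1I(z,\mathcal D)dx.
$$
By \eqref{theta invariance}, the non-negative function $I(z,\C^2)$ is invariant under $SL_2(\Z)$. Put
$$
M(V,H)=\int_{\mathcal F(H)}I(z,\C^2)\frac{dxdy}{y^2}.
$$
Opening the square and writing $u=\sqrt y\Delta_\xi v$, $u'=\sqrt y\Delta_{\xi'}v'$, we find that
\begin{multline}\label{J expansion}
J(y,\mathcal D)=\frac{r^6y^2}{V}\int_B\int_B\sum_{(v,v')\in\mathcal P}e^{-\pi y(|\Pi_\xi v|^2+|\Pi_{\xi'}v'|^2)}\\
\times\int_{\mathcal D}e(q\cdot(u-u'))e^{-\pi|u-p|^2-\pi|u'-p|^2-\pi|\rr\zeta|^2/V}dpdq\,d\xi d\xi'.
\end{multline}
When $q$ is unrestricted, we can use
\begin{equation}\label{q integral}
\int_{\R^2}e(q\cdot(u-u'))e^{-\pi|\rr q|^2/V}dq=r^{-3}Ve^{-\pi V|\rr^{-1}(u-u')|^2}.
\end{equation}
In particular, all terms of $J(y,\C^2)$ are positive. The remaining integral over $p\in\R^2$ is always $O(e^{-c|\rr u|^2/V})$. It is $\gg1$ if $|\rr u|\ll\sqrt V$ and $|u-u'|\ll1$.

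We call $\alpha>0$ \emph{admissible} if for every $\epsilon>0$
\begin{equation}\label{admissible}
M(V,H)\ll V^\epsilon(H+V^\alpha)\qquad(V,H\ge1).
\end{equation}
From \eqref{Z trivial}, \eqref{J expansion} and \eqref{q integral} we obtain $J(y,\C^2)\ll y^2+V^2$ for $y\ge\sqrt3/2$. Thus $\alpha=2$ is admissible.

\begin{lem}\label{lem:consequences}
Let $\alpha$ be admissible. Then for $1\le\rho\le S$
\begin{equation}\label{Z natural}
Z(S,\rho)\ll S^\epsilon\bigl(\rho^6+\rho^4(S/\rho)^{2\alpha}\bigr).
\end{equation}
For any positive $S,\rho,\eta$ and any $\rho_1\ge\max(1,\rho,\eta,\sqrt{\eta S})$ we have
\begin{align}
Z(S,\rho,\eta)&\ll(2+S)^\epsilon\bigl(\rho_1^8+\rho^2\rho_1^2(S/\rho_1)^{2\alpha}\bigr),\label{Z general}\\
Z^\flat(S,\rho,\eta)&\ll(2+S)^\epsilon\bigl(\rho_1^8+\rho^4(S/\rho_1)^{2\alpha}\bigr).\label{Z flat}
\end{align}
\end{lem}
\begin{proof}
Let $V=S^2/\rho^2$ and $Y=\rho^{-2}\le1$. By positivity,
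$$J(y,\C^2)\gg Y^2Z(S,\rho)\qquad(Y/2\le y\le Y).$$
Every point of the rectangle $0\le x\le1$, $Y/2\le y\le Y$ is equivalent to a point of $\mathcal F(2/Y)$. Each orbit meets the rectangle $O(1/Y)$ times, see \cite[Lemma 2.10]{Iw2}. Integrating over the rectangle, we get
$$YZ(S,\rho)\ll Y^{-1}M(V,2/Y),$$
and \eqref{Z natural} follows.

In \eqref{Z general} and \eqref{Z flat}, the pairs with $\|v\|,\|v'\|\ll\rho_1$ contribute $O(\rho_1^8)$ by \eqref{Z trivial}. For the other pairs $\|v\|\asymp\|v'\|$, because $\rho,\eta\le\rho_1$. We split them into dyadic ranges $\|v\|\asymp S'\le S$. Since $\eta\le\rho_1^2/S'$, we can apply Lemma \ref{lem:comparison} and then \eqref{Z natural} to each range.
\end{proof}

\begin{lem}\label{lem:bootstrap}
If $\alpha\in(0,2]$ is admissible, then so is $\alpha-\alpha^3/340$.
\end{lem}
\begin{proof}
Put
$$L=V^{\alpha^2/340}\le\sqrt V,\qquad E=V^\epsilon,\qquad\rho=CEy^{-1/2}.$$
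In this proof $\lesssim$ denotes $\ll$ up to a factor $V^{O(\epsilon)}$. It suffices to show that
\begin{equation}\label{goal}
M(V,H)\lesssim H+(V/L)^\alpha.
\end{equation}
Consider the sets
\begin{gather*}
\mathcal D_1=\{|\rr p|\le\sqrt V/L\},\qquad
\mathcal D_2=\{\dist(\rr q,\R\rr p)\le\sqrt V/L\},\\
\mathcal D^\flat=\{\rr p\in\mathcal C\}.
\end{gather*}
We claim that, with $\mathcal R=y^2(1+1/y)^4$,
\begin{align}
J(y,\C^2)&\ll y^2Z(\rho\sqrt V,\rho,\rho/\sqrt V)+\mathcal R,\label{J0}\\
J(y,\mathcal D_1)&\ll y^2Z(\rho\sqrt V/L,\rho,\rho/\sqrt V)+\mathcal R,\label{J1}\\
J(y,\mathcal D_2)&\ll L^{-1}y^2Z(\rho\sqrt V,\rho,L\rho/\sqrt V)+\mathcal R,\label{J2}\\
J(y,\mathcal D^\flat)&\ll y^2Z^\flat(\rho\sqrt V,\rho,\rho/\sqrt V)+\mathcal R.\label{J3}
\end{align}
To obtain \eqref{J0}, \eqref{J1} and \eqref{J3}, insert \eqref{q integral} in \eqref{J expansion} and truncate each Gaussian at $E$ times its width. By \eqref{Z trivial} the tails contribute $O(\mathcal R)$. For \eqref{J2} we first use $|\vartheta|^2\ge0$ to replace the characteristic function of $\mathcal D_2$ by
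$$\exp\bigl(\pi-\pi L^2\dist(\rr q,\R\rr p)^2/V\bigr).$$
The integral over $q$ is again Gaussian, and it is
$$\ll r^{-3}VL^{-1}\exp\bigl(-cVL^{-2}|\rr^{-1}(u-u')|^2\bigr).$$
We then truncate as before.

First, consider the part of $\mathcal F(H)$ with $y>L$. By \eqref{J0} and \eqref{Z general} with $\rho_1\asymp E$,
$$J(y,\C^2)\lesssim y^2+y(V/y)^\alpha.$$
Hence this part contributes $\lesssim H+(V/L)^\alpha$.

Second, let $\sqrt3/2\le y\le L$ and $\zeta\in\mathcal D_1\cup\mathcal D_2$. We apply \eqref{Z general} to \eqref{J1} with $\rho_1\asymp E$ and to \eqref{J2} with $\rho_1\asymp E\sqrt L$. This gives
$$J(y,\mathcal D_1)+J(y,\mathcal D_2)\lesssim y^2L^3+y(V/L)^\alpha,$$
so the contribution is $\lesssim L^4+(V/L)^\alpha$.

Third, the range $y\le L$, $|\rr\zeta|>L\sqrt V$ contributes
$$\ll e^{-\pi L^2/2}M(2V,L)\ll1.$$

We are left with $z\in\mathcal F(L)$ and
$$|\rr\zeta|\le L\sqrt V,\qquad|\det(\rr p,\rr q)|\ge V/L^2.$$
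Here we move $\zeta$ into $\mathcal D^\flat$ by a modular transformation. In \eqref{theta invariance} we have $\zeta'=q'-ip'$ with
$$|cz+d|\,\rr p'=(cx+d)\rr p+cy\,\rr q.$$
The right-hand side is a linear function of $(c,d)\in\R^2$, with norm $O(L^2\sqrt V)$ and determinant of size $\gg V/L^2$. The ratio of its singular values is therefore $O(L^6)$, and the preimage of $\mathcal C$ contains a sector of angle $\gg L^{-6}$. Such a sector contains a primitive integer vector $(c,d)$ of length $O(L^6)$. A matrix $\gamma$ with this bottom row satisfies
$$\zeta'\in\mathcal D^\flat,\qquad y_0\le\Im\gamma z\le L,\qquad\text{where }y_0\asymp L^{-13}.$$
The rotation $\zeta\mapsto\zeta'$ preserves the measure $e^{-\pi|\rr\zeta|^2/V}dpdq$. Summing over all bottom rows and unfolding, we see that the remaining contribution is
\begin{equation}\label{unfolded}
\ll\int_{y_0}^LJ(y,\mathcal D^\flat)\frac{dy}{y^2}.
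\end{equation}
In this range $\rho^2\ll E^2L^{13}$. By \eqref{J3} and \eqref{Z flat} with $\rho_1^2\asymp E^2L^{14+14/\alpha}$,
$$J(y,\mathcal D^\flat)\lesssim y^2L^{56+56/\alpha}+L^{-14}(V/L)^\alpha.$$
So \eqref{unfolded} is $\lesssim L^{57+56/\alpha}+(V/L)^\alpha$. Finally,
$$L^4\le L^{57+56/\alpha}\le L^{170/\alpha}=V^{\alpha/2}\le(V/L)^\alpha,$$
which proves \eqref{goal}.
\end{proof}

\begin{lem}\label{lem:pairs}
For $1\le\rho\le S$ we have $Z(S,\rho)\ll S^\epsilon\rho^6$, uniformly for all $r$-families.
\end{lem}
\begin{proof}
The iterates of $\alpha\mapsto\alpha-\alpha^3/340$, starting from $2$, tend to zero. By Lemma \ref{lem:bootstrap} every $\alpha>0$ is admissible. Now apply \eqref{Z natural}.
\end{proof}

\section{Spherical harmonics of a domain}\label{section:harmonics}

From now on constants may depend on $\Omega$. They do so only through bounds for the derivatives of a finite atlas of $\Sigma$, the width of a tubular neighbourhood, the number and separation of the umbilics, and the constant in \eqref{umbilic}. Let $T$ be large and put $E=T^\epsilon$ with $\epsilon$ small.

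Let $\nn$ be the outer unit normal of $\Sigma$ in $\Sph$, and write $d\nn=-Wd\sigma$. The operator $W$ has eigenvalues $\kappa_1,\kappa_2$. With $U_k(\cos t)=\sin((k+1)t)/\sin t$ we have
$$f_k(x)=(k+1)\int_\Omega U_k(x\cdot x')d\mu(x').$$
The integrand is an eigenfunction of the Laplacian with eigenvalue $-k(k+2)$. So for $k\ge1$ the divergence theorem gives
\begin{equation}\label{boundary integral}
f_k(x)=-\frac{k+1}{2\pi^2k(k+2)}\int_\Sigma U_k'(x\cdot\sigma)\,(x\cdot\nn)\,d\sigma.
\end{equation}

Using dyadic annuli around the umbilics, we choose a partition of unity on $\Sigma$ consisting of $O(\log T)$ functions $\chi$. Each $\chi$ has a size $r\gg T^{-1/4}$ and a parametrised patch $\sigma:B\to\Sigma$ of sufficiently small diameter, with
$$|d\sigma\,w|\asymp r|w|,\qquad\partial^j\sigma\ll_jr^j\quad(j\ge1).$$
The function $\chi\circ\sigma$ is supported in $[1/4,3/4]^2$ and has bounded derivatives. The patches are of three kinds:
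\begin{itemize}
\item \emph{central} patches, which are centred at an umbilic and have $r=T^{-1/4}$;
\item \emph{annular} patches, all of whose points are at distance $\asymp r$ from an umbilic, with $r\le c$;
\item $O(1)$ \emph{regular} patches, at distance $\gg1$ from $\mathcal U$, for which we set $r=1$.
\end{itemize}

On an annular patch let $\kappa_0$ be the principal curvature at the umbilic, and define $\tau_0\in(0,\pi)$ by $\cot\tau_0=\kappa_0$. On the other patches let $\tau_0=\pi/2$. Put
$$
e_1=\sigma\cos\tau_0+\nn\sin\tau_0,\qquad e_2=-\sigma\sin\tau_0+\nn\cos\tau_0,
$$
and define $\Delta_\xi$ and $\Pi_\xi$ as in Section \ref{section:notation}. Thus $\Pi_\xi$ is the projection to the tangent plane of $\Sigma$ at $\sigma(\xi)$.

\begin{lem}\label{lem:family}
On every annular or regular patch, $(e_1,e_2)$ is an $r$-family with $C_0\ll1$.
\end{lem}
\begin{proof}
We have
$$de_1=(\cos\tau_0-W\sin\tau_0)d\sigma,\qquad de_2=-(\sin\tau_0+W\cos\tau_0)d\sigma,$$
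and both take values in the tangent plane. On an annular patch $W=\kappa_0+O(r)$, and the derivatives of $W$ in $\xi$ are $O(r)$. Hence the first bracket is $O(r)$ and the second is $1/\sin\tau_0+O(r)$. It follows that $X_1,X_2$ are bounded and Lipschitz and that $|X_2w|\gg|w|$. On a regular patch these properties are immediate.

Finally, $A_1X_1+A_2X_2$ is the composition of $r^{-1}d\sigma$ with a symmetric operator whose eigenvalues are
$$A_1r^{-1}(\cos\tau_0-\kappa_i\sin\tau_0)-A_2(\sin\tau_0+\kappa_i\cos\tau_0),\qquad i=1,2.$$
These two linear forms in $A$ have bounded coefficients and determinant $(\kappa_1-\kappa_2)/r$. So \eqref{umbilic} implies the second part of \eqref{nondegenerate}.
\end{proof}

Fix a patch and let
$$g_k(x)=\frac1{k+1}\int_\Sigma\chi(\sigma)U_k'(x\cdot\sigma)\,(x\cdot\nn)\,d\sigma.$$
For $x\in\Sph$ let $\tau_\xi(x)\in\R/2\pi\Z$ be the polar angle of the point $(x\cdot\sigma(\xi),x\cdot\nn(\xi))$. Put $h(x)=r+\dist(x,\R e_1(0))$ if the patch is annular, and $h(x)=1$ otherwise.

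\begin{lem}\label{lem:kernel}
For each $x\in\Sph$ there are complex measures $\omega_{x,j}$ on $\R/2\pi\Z$, where $0\le j\le j_0$ and $j_0\ll1$, such that for all $T\le k\le2T$
\begin{equation}\label{g expansion}
g_k(x)=\sum_{j}\Bigl(\frac{T}{k+1}\Bigr)^j\int e^{i(k+1)t}d\omega_{x,j}(t)+O(T^{-20}).
\end{equation}
For every arc $\mathcal I$ of length at most $1/T$ they satisfy
\begin{multline}\label{measure bound}
|\omega_{x,j}|(\mathcal I)\ll r^2\sum_{\pm}\area\bigl\{\xi\in B:\ |\Pi_\xi x|\le CE\sqrt{h(x)/T},\\
\dist(\pm\tau_\xi(x),\mathcal I)\le CE^2/T\bigr\}.
\end{multline}
\end{lem}
\begin{proof}
Write $h=h(x)$. In this proof derivatives are taken on $\Sigma$, without rescaling. The gradient of $x\cdot\sigma$ is $\Pi x$.

First, assume that $x$ and $-x$ are at distance at least $c$ from the patch. Then $t(\sigma)=\arccos(x\cdot\sigma)$ has bounded derivatives, $|\nabla t|\asymp|\Pi x|$, and
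$$
\frac{U_k'(\cos t)}{k+1}=-\frac{\cos((k+1)t)}{\sin^2t}+\frac{\sin((k+1)t)\cos t}{(k+1)\sin^3t}.
$$
The vector $\Pi x$ and its first derivatives are $O(h)$. This needs proof only for annular patches. There $x=\pm e_1(0)+O(h)$ and $\Pi_\xi e_1(0)=\Pi_\xi(e_1(0)-e_1(\xi))$, while the first derivatives of $e_1$ on $\Sigma$ are $O(r)$. In particular $\nabla^2t\ll h$.

Let $\lambda_0=E\sqrt{h/T}$. By a smooth dyadic partition in $|\Pi x|$ we split the integral into a part with $|\Pi x|\le2\lambda_0$ and parts with $|\Pi x|\asymp\lambda\ge\lambda_0$. For a part of the second kind put $b=\min(\lambda/h,r)$, and note that $b^2\ll\lambda$. The $j$th derivatives of the amplitude are $O(b^{-j})$, and $\nabla^jt\ll\lambda b^{1-j}$ for $j\ge2$. Each integration by parts therefore saves the factor
$$T\lambda b\ge\min(E^2,Er\sqrt{Th})\gg E,$$
so these parts contribute $O(T^{-20})$. In the first part we have $\cos t=(1-|\Pi x|^2)^{1/2}\cos\tau_\xi(x)$, whence $t=\pm\tau_\xi(x)+O(E^2/T)$. Pushing the amplitudes forward under $\pm t$ gives the required measures.

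Second, assume that $x$ or $-x$ is within $c$ of the patch. Since $g_k(-x)=(-1)^kg_k(x)$ and $\tau_\xi(-x)=\tau_\xi(x)+\pi$, we may suppose that it is $x$. Then $h\asymp1$, because $\sin\tau_0\gg1$. Let $\sigma_x$ be the point of $\Sigma$ nearest to $x$, and let $t_0$ be its distance from $x$. The function $x\cdot\sigma$ has a non-degenerate maximum $s_0=\cos t_0$ at $\sigma_x$. By the Morse lemma it equals $s_0-|w|^2$ in coordinates $w\in\R^2$ that cover the patch.

Passing to polar coordinates in $w$, we see that the push-forward of $\chi\,(x\cdot\nn)\,d\sigma$ under $x\cdot\sigma$ has a density $\phi$ that is smooth on $(-\infty,s_0]$ and supported in $(0,s_0]$. It satisfies
$$\phi^{(j)}\ll r^{-2j}\ll T^{j/2},\qquad\phi(s_0)\ll|x\cdot\nn(\sigma_x)|=\sin t_0.$$
Integrating by parts,
$$
(k+1)g_k(x)=\phi(s_0)\frac{\sin((k+1)t_0)}{\sin t_0}-\int_{t_0}^{\pi/2}\phi'(\cos t)\sin((k+1)t)dt,
$$
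where the first term is zero if $t_0=0$. Further integrations by parts give \eqref{g expansion}, with $\omega_{x,j}$ consisting of atoms of mass $O(1/T)$ at $\pm t_0$. The atoms vanish unless $\sigma_x$ lies in the support of $\chi$. In that case the disc of radius $T^{-1/2}$ about $\sigma_x$ lies in the patch. On this disc $|\Pi x|\ll T^{-1/2}$ and $\tau_\xi(x)=\pm t_0+O(1/T)$. This proves \eqref{measure bound}.
\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{normthm}}

\begin{proof}[Proof of Theorem \ref{normthm}]
It suffices to bound the sum over $T\le k\le2T$ by $E^{O(1)}$ for large $T$. We write $\lesssim$ for $\ll$ up to such a factor. The terms with $m>ET$ in \eqref{nu def} are negligible.

By \eqref{boundary integral} and Cauchy's inequality, we may replace $f_k$ by the function $g_k$ of a single patch. We may also restrict $v$ to dyadic ranges
$$|v|\asymp R,\qquad h(\hat v)\asymp h,\qquad\text{where }1\ll R\ll\sqrt{ET},\quad r\ll h\ll1.$$
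Any complex measure $\omega$ on the circle satisfies the large sieve inequality
$$\sum_{T\le k\le2T}\Bigl|\int e^{i(k+1)t}d\omega(t)\Bigr|^2\ll T\sum_{\mathcal I}|\omega|(\mathcal I)^2,$$
where $\mathcal I$ runs over a partition into arcs of length $\asymp1/T$. For fixed $\beta,m,j$ we apply it to $\omega=\sum_v\omega_{\hat v,j}$ and use \eqref{measure bound}. This reduces the theorem to the estimate
\begin{equation}\label{final goal}
Tr^4R^{-2}\mathcal N\lesssim1.
\end{equation}
Here $\mathcal N$ is the integral over $(\xi,\xi')\in B^2$ of the number of pairs $(v,v')\in\mathcal P$ in the given dyadic ranges for which
\begin{equation}\label{conditions}
|\Pi_\xi v|,|\Pi_{\xi'}v'|\le\rho:=CER\sqrt{h/T},\qquad\tau_\xi(\hat v)-\tau_{\xi'}(\hat v')\ll E^2/T.
\end{equation}

The vector $\Delta_\xi v$ has polar angle $\tau_\xi(\hat v)-\tau_0$, and the sine of this angle is $O(h)$. Since $|v|=|v'|$, the lengths of $\Delta_\xi v$ and $\Delta_{\xi'}v'$ differ by $O(\rho^2/R)$. Hence \eqref{conditions} implies
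\begin{equation}\label{Delta difference}
\Delta_\xi v-\Delta_{\xi'}v'=\bigl(O(E^2hR/T),\,O(E^2R/T)\bigr).
\end{equation}

For a central patch we estimate trivially. Given $\xi$ and $\xi'$, there are $\lesssim R^2$ choices of $v$, and then $\lesssim1$ choices of $v'$ by \eqref{Delta difference}. As $Tr^4=1$, we obtain \eqref{final goal}.

Now let the patch be annular or regular, so that Lemma \ref{lem:family} applies. Choose
$$S\asymp rhR,\qquad\eta\asymp\frac{E^2hR}{r^2T},\qquad\rho_1^2\asymp1+\frac{E^2h^2R^2}{rT},$$
with sufficiently large constants, taken in this order. Then $\rho_1\ge\max(1,\rho)$ and $\eta\le\rho_1^2/S$. Moreover,
$$\rho/S\ll E(r^2hT)^{-1/2}\ll ET^{-1/8}.$$
If $h\ll r$, both coordinates of $\rr\Delta_\xi v$ are $O(r^2R)$ and $|\rr\Delta_\xi v|\gg r^2R$. If $h\ge Cr$, the first coordinate is $O(r^2R)$ and the second has size $\asymp rhR$, so $\rr\Delta_\xi v\in\mathcal C$. In both cases $\|v\|\asymp S$, and the same statements hold for $v'$. By \eqref{Delta difference} we conclude that
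$$\mathcal N\le r^{-3}Z_*(S,\rho,\eta),$$
and that $Z_*$ can be replaced by $Z_*^\flat$ when $h\ge Cr$.

Suppose that $\rho_1\le cS$, and apply Lemmas \ref{lem:comparison} and \ref{lem:pairs}. If $h<Cr$, then $\rho_1\lesssim1$ and
$$Tr^4R^{-2}\mathcal N\lesssim TrR^{-2}\rho^2\rho_1^4\lesssim rh.$$
If $h\ge Cr$, then $\rho_1^2\lesssim1/r$ and
$$Tr^4R^{-2}\mathcal N\lesssim TrR^{-2}\rho^4\rho_1^2\lesssim h^2R^2/T.$$
Both bounds imply \eqref{final goal}.

Suppose finally that $\rho_1>cS$. Since
$$E^2h^2R^2/(rT)\asymp E^2S^2/(r^3T)\ll E^2T^{-1/4}S^2,$$
this forces $S\ll1$. There are $O(R^2)$ vectors $v\in\Lambda^\sharp$ with $\|v\|\ll1$ and $|v|\ll R$. For these vectors $\Delta_\xi v=\Delta_0v+O(1)$ by \eqref{derivatives}, so \eqref{Delta difference} gives $|v-v'|\lesssim1$. Thus only $\lesssim R^2$ pairs occur. Covering $B$ by $O(1)$ small squares and using Lemma \ref{lem:sublevel}, we find that each pair contributes $O(\rho^2/S^2)$ to $\mathcal N$. Therefore
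$$Tr^4R^{-2}\mathcal N\lesssim\frac{Tr^4}{r^2hT}=\frac{r^2}{h}\ll1.$$
This proves \eqref{final goal} in all cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We may assume that $n$ is large. Put $T=n^{1/3}$, and let $\Omega_-\subset\Omega\subset\Omega_+$ be the domains bounded by the two parallel surfaces at distance $1/T$ from $\Sigma$. The parallel surface at signed distance $t$ has principal curvatures
$$\frac{\kappa_i\cos t+\sin t}{\cos t-\kappa_i\sin t},\qquad i=1,2.$$
For small $t$ it satisfies \eqref{umbilic} uniformly, and the other data listed at the beginning of Section \ref{section:harmonics} are uniform as well. Hence \eqref{norm bound} holds for the harmonics $f_k^\pm$ of $\Omega_\pm$, with a constant independent of $n$.

Let $\psi$ be a smooth non-negative zonal kernel of mass one, supported at distances at most $1/T$, whose Laplacian has $L^1$-norm $O(T^2)$. Convolution with $\psi$ multiplies the harmonics of degree $k$ by a number $\hat\psi(k)\ll(1+k/T)^{-2}$. Furthermore,
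$$\mathbf 1_{\Omega_-}*\psi\le\mathbf 1_\Omega\le\mathbf 1_{\Omega_+}*\psi.$$
We sum these inequalities over the points $\hat v$ with $Q(v)=n$. Using $\mu(\Omega_\pm)=\mu(\Omega)+O(1/T)$, the standard bound $N(n)\ll n^{1+\epsilon}$ and Lemma \ref{lem:Deligne}, we obtain
$$
N(n,\Omega)-\mu(\Omega)N(n)\ll\frac{n^{1+\epsilon}}{T}+n^{1/2+\epsilon}\sum_\pm\sum_{k\ge1}\frac{\nu(f_k^\pm)^{1/2}}{(1+k/T)^2}.
$$
By Cauchy's inequality on dyadic ranges of $k$ and Theorem \ref{normthm}, the last sum is $O(T^{1/2+\epsilon})$. Since $T=n^{1/3}$, this gives \eqref{main formula}.
\end{proof}

\end{document}
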